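\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ind}{\operatorname{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Dirac operators of Krein type and Payne's conjecture]{Dirac operators of Krein type and Payne's conjecture on membrane and buckling eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1955 Payne conjectured that the Dirichlet eigenvalues $\lambda_n$ and the buckling eigenvalues $\Lambda_n$ of a planar domain satisfy $\lambda_{n+1}\le\Lambda_n$, and he proved this for $n=1$. In this article we prove the conjecture for all odd $n$ and all planar open sets of finite measure. The proof places a self-adjoint Dirac operator, all of whose nonzero eigenvalues have even multiplicity, between the two problems. For sets with an $m$-fold rotational symmetry we also obtain all $n$ that are not divisible by $m$. Afterwards we use a Weyl function to show that every bounded smooth domain in $\R^d$, $d\ge2$, satisfies $\lambda_{n+M}\le\Lambda_n$ for each fixed $M$ and all large $n$, with no assumption on its periodic billiard trajectories. Hence, in a smooth planar domain the conjecture can fail only at finitely many indices, all of them even. We do not exclude these remaining cases.
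\end{abstract}

\maketitle

\section{Introduction}

Comparison theorems for the eigenvalues of different boundary value problems on one domain form a classical part of spectral geometry. The variational principle usually gives an inequality between eigenvalues with the same index, and the difficulty lies in shifting the index. This paper deals with such a shift for the vibrating membrane and the buckling of a clamped plate. Although both problems are scalar, our main tool is the extension theory of the Dirac operator.

\subsection{Membrane and buckling eigenvalues}
Let $\Omega\subset\R^d$ be a nonempty open set of finite measure. We denote by $0<\lambda_1\le\lambda_2\le\dots$ and $0<\Lambda_1\le\Lambda_2\le\dots$ the eigenvalues, repeated according to multiplicity, of
\begin{equation*}
 -\Delta g=\lambda g,\quad g\in H^1_0(\Omega),\qquad\text{and}\qquad
 \Delta^2v=-\Lambda\Delta v,\quad v\in H^2_0(\Omega),
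\end{equation*}
respectively. It is elementary that $\lambda_n\le\Lambda_n$. Payne \cite{P55} showed that $\lambda_2\le\Lambda_1$ in planar domains, with equality for the disk, and conjectured that
\begin{equation}\label{payne}
 \lambda_{n+1}\le\Lambda_n
\end{equation}
holds for all $n\in\N$.

\subsection{Earlier work}
Payne's proof uses first derivatives of the lowest buckling eigenfunction as trial functions for the membrane. The conjecture was later discussed by Friedlander \cite{F04}. In a simply connected planar domain the numbers $\Lambda_n$ are the eigenvalues of the Stokes operator, and Kelliher \cite{K10} proved the strict unshifted inequality for the Stokes operator in planar domains. In one dimension \eqref{payne} is false, see \cite{L11} and Section~\ref{sec_1d}. Two-term asymptotics for $\Lambda_n$ would give \eqref{payne} for large $n$. They were conjectured in \cite{BLPS21} and proved there for balls, but the usual route to such asymptotics requires a nonperiodicity condition on the billiard flow. To the best of our knowledge, \eqref{payne} was not known in general planar domains for any $n\ge2$.

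Much more is known about the corresponding question for Neumann and Dirichlet eigenvalues. The shift by one was established by Friedlander \cite{F91} with the help of the Dirichlet-to-Neumann map, and larger shifts are the subject of \cite{Fi26,FG24,R26}. Friedlander's argument rests on the fact that plane waves are null vectors of the relevant boundary form. For the buckling problem plane waves give the wrong sign.

\subsection{Dirac operators and extension theory}
Our construction has a parallel in the treatment of Dirac operators with singular interactions by Behrndt, Holzmann, Stelzer, and Stenzel \cite{BHSS24}. To reach critical interaction strengths, they correct one of their boundary maps so that it vanishes on the kernel of the maximal operator. The Weyl function then becomes the difference of its values at $z$ and at $0$, see \cite[Section~4.3]{BHSS24}. They analyze the resulting operators through the $2\times2$ block structure of the Dirac matrices and a Schur complement \cite[Section~6]{BHSS24}.

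We consider the analogue of the extension on which the corrected boundary map vanishes. If $S$ is the minimal Dirac operator, this extension is
\begin{equation}\label{def_A}
 A=S^*\upharpoonright\big(\dom S\,\dot+\,\ker S^*\big).
\end{equation}
For the Laplacian, \eqref{def_A} is the Krein--von Neumann extension, whose nonzero eigenvalues are known to be the buckling eigenvalues \cite{AGMST10,G83}. For the planar Dirac operator it has two useful features. Eliminating one spinor component by a Schur complement relates $A$ to both scalar problems. Moreover, $A$ commutes with time reversal, so that its eigenvalues are subject to the Kramers degeneracy familiar from quantum mechanics.

\subsection{Content of this paper}
Let $d=2$ and let $0<\kappa_1\le\kappa_2\le\dots$ be the positive eigenvalues of $A$. In Theorem~\ref{thm_odd} we prove that
\begin{equation*}
 \lambda_{2j}\le\kappa_{2j}^2=\kappa_{2j-1}^2\le\Lambda_{2j-1},\qquad j\in\N.
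\end{equation*}
This is Payne's conjecture for every odd index. No assumption on the regularity or the topology of $\Omega$ is needed. If $\Omega$ is invariant under a rotation of order $m$, then \eqref{payne} also holds whenever $m$ does not divide $n$, see Theorem~\ref{thm_sym}.

Even indices need a different argument, because in one dimension \eqref{payne} holds for all odd $n$ and fails for all even $n$. In Theorem~\ref{thm_smooth} we show for every bounded $C^\infty$-domain in $\R^d$, $d\ge2$, and every $M\in\N$ that
\begin{equation*}
 \lambda_{n+M}\le\Lambda_n\qquad\text{for all sufficiently large }n.
\end{equation*}
Here we use the Weyl function of the Laplacian, again normalized to vanish at $0$. It has negative directions as soon as some billiard trajectory turns by more than $2\pi$ before it repeats itself, and we prove that such a trajectory exists whenever $d\ge2$.

These results fall short of the full conjecture. In the plane, \eqref{payne} remains open for even $n$ in general open sets, and for finitely many even $n$ in each smooth domain.

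\subsection{Structure of the paper}
Section~\ref{sec_abstract} collects the abstract properties of the extension \eqref{def_A}. The interval is treated in Section~\ref{sec_1d} as a model case. Planar sets are considered in Section~\ref{sec_2d}, and smooth domains in Section~\ref{sec_smooth}.

\subsection*{Notations}
All function spaces are complex. Unless indicated otherwise, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Omega)$ or $L^2(\Omega;\C^2)$. For a Hermitian form $\mathfrak t$ we write $\mathfrak t[f]=\mathfrak t(f,f)$, and $\ind(\mathfrak t)$ is the maximal dimension of a subspace on which $\mathfrak t[f]\le0$. For $k>0$ we set
\begin{align*}
 \mathfrak d_k[g]&=\|\nabla g\|^2-k^2\|g\|^2, && g\in H^1_0(\Omega),\\
 \mathfrak b_k[v]&=\|\Delta v\|^2-k^2\|\nabla v\|^2, && v\in H^2_0(\Omega).
\end{align*}
By the min-max principle,
\begin{equation*}
 N_D(k):=\#\{n:\lambda_n\le k^2\}=\ind(\mathfrak d_k),\qquad
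 N_B(k):=\#\{n:\Lambda_n\le k^2\}=\ind(\mathfrak b_k).
\end{equation*}

\section{Extensions of Krein type}\label{sec_abstract}

In this section $S$ is a densely defined closed symmetric operator in a Hilbert space $\mathcal H$. We assume that $\|S\psi\|\ge c\|\psi\|$ for some $c>0$ and that $\dom S$, equipped with the graph norm, is compactly embedded in $\mathcal H$. The operator $S$ need not be semibounded. As $\dom S\cap\ker S^*=\ker S=\{0\}$, the sum in \eqref{def_A} is direct.

We will use the following consequence of the spectral theorem. If $K$ is compact and self-adjoint and $t>0$, then
\begin{equation}\label{count}
 \ind\big(((I-tK)\,\cdot\,,\cdot)\big)=\#\{\text{eigenvalues of }K\text{ in }[1/t,\infty)\}.
\end{equation}
The next proposition is standard in spirit, cf.~\cite{AGMST10} for positive $S$.

\begin{proposition}\label{prop_abstract}
The operator $A$ in \eqref{def_A} is self-adjoint, and its nonzero spectrum is discrete. Moreover, the following holds:
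\begin{itemize}
\item[(i)] For $k>0$ the number $N_A(k)$ of eigenvalues of $A$ in $(0,k]$ equals $\ind(\mathfrak a_k)$, where
\begin{equation*}
 \mathfrak a_k[\psi]=\|S\psi\|^2-k(S\psi,\psi),\qquad\psi\in\dom S.
\end{equation*}
\item[(ii)] If $\Theta$ is an antiunitary operator with $\Theta^2=-I$, $\Theta\dom S=\dom S$, and $S\Theta=\Theta S$, then every nonzero eigenvalue of $A$ has even multiplicity.
\end{itemize}
\end{proposition}

\begin{proof}
The range of $S$ is closed, and hence $\mathcal H=\ran S\oplus\ker S^*$. Let $P$ be the orthogonal projection onto $\ran S$ and consider the compact operator $K=PS^{-1}$ in $\ran S$. For $\psi,\phi\in\dom S$ one has
\begin{equation*}
 (KS\psi,S\phi)=(\psi,S\phi)=(S\psi,\phi)=(S\psi,KS\phi),
\end{equation*}
so $K$ is self-adjoint. If $KS\psi=0$, then $\psi\in\dom S\cap\ker S^*$, so $K$ is injective. Since
\begin{equation*}
 \dom A=P\dom S\oplus\ker S^*=\ran K\oplus\ker S^*
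\end{equation*}
and $AKS\psi=AP\psi=S\psi$, we obtain $A=K^{-1}\oplus0$. This proves the first assertion. Item~(i) follows from \eqref{count} and $\mathfrak a_k[\psi]=((I-kK)S\psi,S\psi)$.

Under the assumptions of (ii), $\Theta$ leaves $\ran S$ and its orthogonal complement invariant, and hence it commutes with $K$. On an eigenspace of $K$ of dimension $r$ it acts, in an orthonormal basis, as $x\mapsto U\overline x$ with a matrix $U$ satisfying $U\overline U=-I_r$. Taking determinants gives $|\det U|^2=(-1)^r$, so $r$ is even.
\end{proof}

\section{The one-dimensional case}\label{sec_1d}

The interval $\Omega=(0,\pi)$ already shows the role of parity. Here $\lambda_n=n^2$. With $t=x-\pi/2$, the buckling eigenfunctions with eigenvalue $k^2$ are the multiples of
\begin{equation*}
 \cos kt-\cos\tfrac{k\pi}2\quad\text{if }\sin\tfrac{k\pi}{2}=0,\qquad
 \sin kt-kt\cos\tfrac{k\pi}2\quad\text{if }\tan\tfrac{k\pi}2=\tfrac{k\pi}2.
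\end{equation*}
The first equation has the positive roots $k=2j$, and the second one has exactly one root in each interval $(2j,2j+1)$, $j\in\N$, and no other positive roots. Therefore
\begin{equation*}
 \Lambda_{2j-1}=\lambda_{2j}\qquad\text{and}\qquad\Lambda_{2j}<\lambda_{2j+1}.
\end{equation*}

Now let $S(f,g)=(-ig',-if')$ on $H^1_0(\Omega;\C^2)$. Then $\ker S^*$ consists of the constants, and $A$ is the Dirac operator with periodic boundary conditions. Its positive eigenvalues are the numbers $2j$, each with multiplicity two. Their squares are exactly the common values of $\Lambda_{2j-1}$ and $\lambda_{2j}$. In the plane these equalities turn into inequalities.

\section{Planar open sets of finite measure}\label{sec_2d}

Throughout this section $\Omega\subset\R^2$ is a nonempty open set of finite measure.

\subsection{The Dirac operator and its Schur complement}
Let
\begin{equation*}
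 \cD=-i(\partial_1+i\partial_2),\qquad\cD^*=-i(\partial_1-i\partial_2).
\end{equation*}
Then $\cD^*\cD=\cD\cD^*=-\Delta$, and integration by parts gives
\begin{equation}\label{parts}
 (\cD f,g)=(f,\cD^*g),\qquad\|\cD f\|=\|\cD^*f\|=\|\nabla f\|,\qquad f,g\in H^1_0(\Omega).
\end{equation}
The minimal massless Dirac operator in $L^2(\Omega;\C^2)$ is
\begin{equation*}
 S(f,g)=(\cD^*g,\cD f),\qquad\dom S=H^1_0(\Omega;\C^2).
\end{equation*}
It is symmetric and satisfies $\|S\psi\|=\|\nabla\psi\|\ge\lambda_1^{1/2}\|\psi\|$. As $\Omega$ has finite measure, $H^1_0(\Omega)$ is compactly embedded in $L^2(\Omega)$. Hence Proposition~\ref{prop_abstract} applies. We denote the positive eigenvalues of the extension $A$, repeated according to multiplicity, by $\kappa_1\le\kappa_2\le\dots$.

The first identity in the next lemma is the Schur complement factorization of $\mathfrak a_k$.

\begin{lemma}\label{lem_schur}
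For $k>0$ the following holds:
\begin{itemize}
\item[(i)] $\mathfrak a_k[(f,g)]=\|\cD f-kg\|^2+\mathfrak d_k[g]$ for all $f,g\in H^1_0(\Omega)$.
\item[(ii)] $\mathfrak a_k[(kv,\cD v)]=\mathfrak d_k[\cD v]=\mathfrak b_k[v]$ for all $v\in H^2_0(\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{parts},
\begin{equation*}
 \mathfrak a_k[(f,g)]=\|\cD f\|^2+\|\nabla g\|^2-2k\operatorname{Re}(\cD f,g),
\end{equation*}
and (i) follows by completing the square. If $v\in H^2_0(\Omega)$, then $\cD v\in H^1_0(\Omega)$, and the square in (i) vanishes for $(f,g)=(kv,\cD v)$. Finally, \eqref{parts} gives $\|\cD v\|=\|\nabla v\|$ and $\|\nabla\cD v\|=\|\cD^*\cD v\|=\|\Delta v\|$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop_sandwich}
For all $k>0$ one has $N_B(k)\le N_A(k)\le N_D(k)$, and $N_A(k)$ is even.
\end{proposition}

\begin{proof}
The map $v\mapsto(kv,\cD v)$ is linear and injective. By Lemma~\ref{lem_schur}~(ii) it sends a subspace on which $\mathfrak b_k\le0$ to a subspace on which $\mathfrak a_k\le0$. Together with Proposition~\ref{prop_abstract}~(i) this yields $N_B(k)\le N_A(k)$.

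Next, let $W$ be a subspace on which $\mathfrak a_k\le0$. If $(f,0)\in W$, then $\|\cD f\|=0$ by Lemma~\ref{lem_schur}~(i), and hence $f=0$. Thus $(f,g)\mapsto g$ is injective on $W$, and $\mathfrak d_k\le0$ on its image by the same identity. This shows $N_A(k)\le N_D(k)$.

It remains to check the parity. The operator $\Theta(f,g)=(\overline g,-\overline f)$ is antiunitary, leaves $\dom S$ invariant, and satisfies $\Theta^2=-I$. From $\cD^*\overline f=-\overline{\cD f}$ and $\cD\overline g=-\overline{\cD^*g}$ we get
\begin{equation*}
 S\Theta(f,g)=(-\cD^*\overline f,\cD\overline g)=(\overline{\cD f},-\overline{\cD^*g})=\Theta S(f,g).
\end{equation*}
Now Proposition~\ref{prop_abstract}~(ii) gives the claim.
\end{proof}

\subsection{Odd indices}
We can now prove the first main result.

\begin{theorem}\label{thm_odd}
Let $\Omega\subset\R^2$ be a nonempty open set of finite measure. Then
\begin{equation*}
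 \lambda_{2j}\le\kappa_{2j}^2=\kappa_{2j-1}^2\le\Lambda_{2j-1},\qquad j\in\N.
\end{equation*}
In particular, $\lambda_{n+1}\le\Lambda_n$ holds for every odd $n$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_sandwich}, $A$ has infinitely many positive eigenvalues, and $\lambda_n\le\kappa_n^2\le\Lambda_n$ for all $n$. Since $N_A$ takes only even values, one has $\kappa_{2j-1}=\kappa_{2j}$.
\end{proof}

\begin{remark}
Let $j_{\ell,1}$ be the first positive zero of the Bessel function $J_\ell$. In the unit disk one has $\lambda_2=\Lambda_1=j_{1,1}^2$ and $\lambda_4=\Lambda_3=j_{2,1}^2$. Hence equality occurs in Theorem~\ref{thm_odd} beyond the case treated by Payne. In smooth simply connected domains the theorem also improves the inequality of \cite{K10} for the $n$-th Stokes eigenvalue by one index, for every odd $n$.
\end{remark}

\subsection{Sets with rotational symmetry}
A rotational symmetry restricts the possible exceptions further.

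\begin{theorem}\label{thm_sym}
Let $\Omega\subset\R^2$ be a nonempty open set of finite measure that is invariant under the rotation by $2\pi/m$ about the origin, where $m\in\N$. Then $\lambda_{n+1}\le\Lambda_n$ holds unless $n$ is divisible by both $2$ and $m$. In particular, \eqref{payne} holds for all $n$ if $\Omega$ is invariant under all rotations.
\end{theorem}

\begin{proof}
Assume that $\Lambda_n<\lambda_{n+1}$ and put $k^2=\Lambda_n$. Then $n\le N_B(k)\le N_D(k)\le n$, and $n$ is even by Theorem~\ref{thm_odd}.

Identify $\R^2$ with $\C$. For $r\in\mathbb Z/m\mathbb Z$ let $X_r$ be the space of functions with $f(e^{2\pi i/m}z)=e^{2\pi ir/m}f(z)$. These spaces reduce both eigenvalue problems. Let $b_r$ and $d_r$ be the values of $\ind$ for the restrictions of $\mathfrak b_k$ and $\mathfrak d_k$ to $X_r$, so that $\sum_rb_r=\sum_rd_r=n$.

If $\mathfrak b_k[v]\le0$, then
\begin{equation*}
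 \|\nabla v\|^2\le\|\Delta v\|\,\|v\|\le k\|\nabla v\|\,\|v\|,
\end{equation*}
that is, $\mathfrak d_k[v]\le0$. Hence $b_r\le d_r$. Moreover, $\cD=-2i\partial_{\overline z}$ maps $H^2_0(\Omega)\cap X_r$ injectively into $H^1_0(\Omega)\cap X_{r+1}$, and Lemma~\ref{lem_schur}~(ii) gives $b_r\le d_{r+1}$. As the sums agree, all these inequalities are equalities. Thus $d_r=d_{r+1}$ for all $r$, and $n=md_0$.
\end{proof}

\section{Smooth domains in arbitrary dimension}\label{sec_smooth}

In this section $\Omega\subset\R^d$, $d\ge2$, is a bounded domain with $C^\infty$-boundary $\Sigma$ and outer unit normal $\nu$. We write $(\cdot,\cdot)_\Sigma$ for the inner product in $L^2(\Sigma)$.

\subsection{A criterion in terms of the Weyl function}
Let $\mathcal N_0$ be the Dirichlet-to-Neumann map for harmonic functions in $\Omega$. It is a classical pseudodifferential operator of order one on $\Sigma$ with principal symbol $|\xi|$, see \cite[Chapter~7, Section~11]{T11}. On the space
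\begin{equation*}
 \mathcal H_k=\{u\in H^2(\Omega):(\Delta+k^2)u=0\}
\end{equation*}
we consider the form
\begin{equation*}
 \mathfrak m_k[u]=(\mathcal N_0u-\partial_\nu u,u)_\Sigma .
\end{equation*}
The Weyl function $M$ of the Dirichlet Laplacian is minus the Dirichlet-to-Neumann map. Thus, away from the Dirichlet spectrum, $\mathfrak m_k$ is the form of $M(k^2)-M(0)$. The following lemma is a variant of the counting argument in \cite{F91}, see also \cite{F04}, and we do not claim it as new.

\begin{lemma}\label{lem_weyl}
The form $\mathfrak m_k$ is Hermitian. If it is negative definite on a subspace $Y\subset\mathcal H_k$, then $N_D(k)\ge N_B(k)+\dim Y$.
\end{lemma}

\begin{proof}
Let $G$ be the inverse of the Dirichlet Laplacian, and let $\mathfrak p(f,g)=((I-k^2G)f,g)$ on $L^2(\Omega)$. By \eqref{count} one has $\ind(\mathfrak p)=N_D(k)$. For $v\in H^2_0(\Omega)$ we have $G\Delta v=-v$, and hence $\mathfrak p[\Delta v]=\mathfrak b_k[v]$.

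For $u\in\mathcal H_k$ the function $h=(I-k^2G)u$ is harmonic and has the same trace as $u$. Therefore
\begin{equation*}
 \mathfrak p(u,\Delta v)=(h,\Delta v)=0,\qquad v\in H^2_0(\Omega),
\end{equation*}
and Green's formula gives
\begin{equation*}
 k^2\mathfrak p[u]=(-\Delta u,h)=\|\nabla h\|^2-(\partial_\nu u,u)_\Sigma=\mathfrak m_k[u].
\end{equation*}
Choose $V\subset H^2_0(\Omega)$ of dimension $N_B(k)$ with $\mathfrak b_k\le0$ on $V$. The spaces $\Delta V$ and $Y$ are $\mathfrak p$-orthogonal. They intersect trivially, since $\mathfrak p$ is negative definite on $Y$. Thus $\mathfrak p\le0$ on $\Delta V\dot+Y$, which has dimension $N_B(k)+\dim Y$.
\end{proof}

\subsection{Billiard trajectories with large total curvature}
Let $\cB$ be the set of pairs $(y,\xi)$ with $y\in\Sigma$, $\xi\in T_y\Sigma$, and $0<|\xi|<1$. To such a pair we associate the angle and the inward direction
\begin{equation*}
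 \gamma=\arccos|\xi|\in(0,\tfrac\pi2),\qquad\omega=\xi-\sin\gamma\;\nu(y).
\end{equation*}
Let $y'$ be the first point at which the ray $y+t\omega$, $t>0$, meets $\Sigma$, and let $\xi'$ be the component of $\omega$ tangent to $\Sigma$ at $y'$. If $(y',\xi')\in\cB$, we set $\beta(y,\xi)=(y',\xi')$. The billiard map $\beta$ is an injective local diffeomorphism, it is defined on an open subset of $\cB$ of full measure, and it preserves the measure $d\sigma\,d\xi$; see \cite[Chapter~6]{CFS82}.

By a \emph{segment} we mean a sequence of pairwise distinct points $(y_j,\xi_j)=\beta^j(y_0,\xi_0)$, $0\le j\le J$. We denote the corresponding angles and directions by $\gamma_j$ and $\omega_j$, and we put $\ell_j=|y_{j+1}-y_j|$. At $y_j$ the trajectory turns by the angle $2\gamma_j$.

We use Fenchel's theorem for polygons \cite{M50}: the exterior angles of a closed polygon in $\R^d$ add up to at least $2\pi$, and equality holds only for a planar convex polygon traversed once.

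\begin{proposition}\label{prop_orbit}
There exists a segment with $\gamma_0+\dots+\gamma_J>\pi$.
\end{proposition}

\begin{proof}
Assume that there is no such segment. By Poincar\'e's recurrence theorem, $\sum_{j\ge0}\gamma_j=\infty$ along almost every orbit, and hence almost every orbit is periodic. If $p$ is the minimal period of a periodic orbit, then $\gamma_0+\dots+\gamma_{p-1}\le\pi$. By Fenchel's theorem the orbit is a planar convex polygon with
\begin{equation}\label{sum_pi}
 \gamma_0+\dots+\gamma_{p-1}=\pi,
\end{equation}
and $p\ge3$ because $\gamma_j<\pi/2$. We derive a contradiction separately for $d=2$ and $d\ge3$.

\emph{Case 1: $d=2$.} In this case $C$ denotes constants that depend only on $\Omega$. Let $\varepsilon>0$ be small and consider a periodic orbit with $|\xi_0|<\varepsilon$. Put $\vartheta=\pi/2-\gamma_0$, so that $\sin\vartheta<\varepsilon$. The polygon has the interior angle $2\vartheta$ at $y_0$, and so it stays within distance $\varepsilon\diam\Omega$ of the normal line at $y_0$.

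Let $\varphi_j$ be the angle from $-\nu(y_0)$ to $\omega_j$, with the orientation chosen such that
\begin{equation*}
 \varphi_0=-\vartheta,\qquad\varphi_j=\varphi_{j-1}+2\gamma_j,\qquad\varphi_{p-1}=\pi+\vartheta.
\end{equation*}
By convexity, $\sum_j\ell_j|\sin\varphi_j|$ is twice the width of the polygon in the direction tangent to $\Sigma$ at $y_0$. It is therefore at most $4\varepsilon\diam\Omega$. Next, $\Omega$ satisfies an interior ball condition with some radius $\rho>0$, which gives $\ell_{j-1},\ell_j\ge2\rho\sin\gamma_j$. Hence
\begin{equation}\label{trapez}
 \sum_{j=1}^{p-1}\gamma_j\big(|\sin\varphi_{j-1}|+|\sin\varphi_j|\big)\le C\varepsilon .
\end{equation}
For $\varphi\in[a,b]$ and $0<b-a\le2\pi/3$ one has
\begin{equation*}
 |\sin\varphi|=\frac{|\sin(b-\varphi)\sin a+\sin(\varphi-a)\sin b|}{\sin(b-a)}\le2\big(|\sin a|+|\sin b|\big).
\end{equation*}
If $\gamma_j\le\pi/3$ for all $1\le j\le p-1$, then \eqref{trapez} would give $\int_0^\pi\sin\varphi\,d\varphi\le C\varepsilon$, which is false for small $\varepsilon$. Thus $\gamma_i>\pi/3$ for some $i\ne0$. For this index \eqref{trapez} yields
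\begin{equation*}
 \sin2\gamma_i\le|\sin\varphi_{i-1}|+|\sin\varphi_i|\le C\varepsilon,
\end{equation*}
and hence $\pi/2-\gamma_i\le C\varepsilon$. By \eqref{sum_pi} all vertices other than $y_0$ and $y_i$ satisfy $\gamma_j\le C\varepsilon$, and there is at least one such vertex.

We have shown that a periodic orbit which meets $E=\{|\xi|<\varepsilon\}$ has at most two points in $E$ and at least one point in $F=\{\gamma\le C\varepsilon\}$. Since $\beta$ preserves the measure and almost every orbit is periodic, it follows that $|E|\le2|F|$. But $|E|=2\varepsilon|\Sigma|$ and $|F|=2(1-\cos C\varepsilon)|\Sigma|$, a contradiction for small $\varepsilon$.

\emph{Case 2: $d\ge3$.} Fix a periodic orbit with minimal period $p$. For all initial points in a small neighborhood $\mathcal O$ of $(y_0,\xi_0)$, the iterates $\beta^0,\dots,\beta^{p-1}$ are distinct and $\gamma_0+\dots+\gamma_p>\pi$. By our assumption $\beta^p$ coincides with one of the earlier iterates, and by injectivity with $\beta^0$. Hence all these orbits are planar and satisfy \eqref{sum_pi}.

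The plane of an orbit contains the normals at its vertices. By transversality, the pair of its $j$-th and $(j+1)$-st vertex fills an open subset of $\Sigma\times\Sigma$ as the initial point varies in $\mathcal O$. Therefore, there are connected neighborhoods $U_j\subset\Sigma$ of $y_j$ such that
\begin{equation}\label{coplanar}
 \nu(y)=a\,(y-y')+b\,\nu(y'),\qquad y\in U_j,\ y'\in U_{j+1},
\end{equation}
with real coefficients $a,b$ depending on $y$ and $y'$. Here $y-y'$ is parallel to neither of the two normals.

Fix $y'$ and let $Z$ be a skew-symmetric matrix with $Z\nu(y')=0$. By \eqref{coplanar} the field $X(y)=Z(y-y')$ is tangent to $U_j$. Its flow consists of rotations, so the shape operator satisfies $d\nu(X)=Z\nu=aX$. As $Z$ varies, $X(y)$ runs through the hyperplane of $T_y\Sigma$ orthogonal to $y-y'$. As $y'$ varies, these hyperplanes cover an open subset of $T_y\Sigma$, because $d\ge3$. Hence $d\nu=aI$ at $y$. Thus $U_j$ is totally umbilical and lies on a sphere or a hyperplane.

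If $a\ne0$, then by \eqref{coplanar} the center $y-\nu(y)/a$ lies on every normal line of $U_{j+1}$. If $a=0$, then the normals of $U_j$ and $U_{j+1}$ are parallel. Consequently, the sets $U_j$ lie either on concentric spheres or on parallel hyperplanes. In the first case $\cos\gamma_j=L/R_j$, where $R_j$ are the radii and $L$ is the distance from the center to the line containing the first chord. In the second case $\gamma_j=\gamma_0$ for all $j$. In both cases $\gamma_0+\dots+\gamma_{p-1}$ is a strictly increasing function of $\gamma_0$, which contradicts \eqref{sum_pi} on $\mathcal O$.
\end{proof}

\subsection{Beams along a segment}
We fix a segment as in Proposition~\ref{prop_orbit} and construct elements of $\mathcal H_k$ that concentrate on its chords. The construction is an elementary version of the method of Gaussian beams \cite{R82}.

For $k$-dependent functions on $\Sigma$ we write $f\sim g$ if $f-g\to0$ in $L^2(\Sigma)$ as $k\to\infty$. Near $y_j$ we parametrize $\Sigma$ by
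\begin{equation*}
 \Psi_j(s)=y_j+s+\big(\tfrac12Q_j(s)+O(|s|^3)\big)\nu(y_j),\qquad s\in T_j:=T_{y_j}\Sigma,
\end{equation*}
with a quadratic form $Q_j$. For a Schwartz function $a\in\cS(T_j)$ we define the wave packet $\Phi_j[a]\in C^\infty(\Sigma)$ by
\begin{equation*}
 \Phi_j[a](\Psi_j(s))=k^{(d-1)/4}e^{ik\xi_j\cdot s}\,a(k^{1/2}s)\,\chi_j(s),
\end{equation*}
where $\chi_j$ is a fixed cutoff function equal to one near $s=0$. Then $\|\Phi_j[a]\|_{L^2(\Sigma)}\to\|a\|_{L^2(T_j)}$, and
\begin{equation}\label{packet}
 k^{-1}\nabla_\Sigma\Phi_j[a]\sim i\xi_j\Phi_j[a],\qquad k^{-1}\mathcal N_0\Phi_j[a]\sim\cos\gamma_j\,\Phi_j[a].
\end{equation}
The second relation is the standard action of a pseudodifferential operator on a wave packet.

Packets with different indices $j\ne l$ are asymptotically orthogonal. This is clear if $y_j\ne y_l$. If $y_j=y_l$, then $\xi_j\ne\xi_l$, and it follows from the Riemann--Lebesgue lemma.

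\begin{lemma}\label{lem_beam}
Let $0\le j<J$. There are linear maps $\cS(T_j)\ni a\mapsto a'\in\cS(T_{j+1})$, independent of $k$, and $\cS(T_j)\ni a\mapsto B\in\mathcal H_k$ such that
\begin{equation*}
 \sin\gamma_{j+1}\|a'\|^2_{L^2(T_{j+1})}=\sin\gamma_j\|a\|^2_{L^2(T_j)}
\end{equation*}
and, on $\Sigma$,
\begin{equation*}
 B\sim\Phi_j[a]+e^{ik\ell_j}\Phi_{j+1}[a'],\qquad k^{-1}\nabla B\sim i\omega_jB .
\end{equation*}
\end{lemma}

\begin{proof}
We drop the index on $\omega_j$ and $\ell_j$ and write $x=y_j+t\omega+x^\perp$ with $x^\perp\in\omega^\perp$.

\emph{Step 1.} Let $g\in\cS(\omega^\perp)$, and let $\chi\in C_0^\infty(\omega^\perp)$ be supported in $\{|\eta|<1/2\}$ and equal to one near $0$. Define $g_k(t,\cdot)$ by its Fourier transform
\begin{equation*}
 \widehat g_k(t,\eta)=\chi(k^{-1/2}\eta)\,\widehat g(\eta)\exp\Big(ikt\big(\sqrt{1-|\eta|^2/k}-1\big)\Big),
\end{equation*}
and put
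\begin{equation*}
 b(x)=k^{(d-1)/4}e^{ikt}g_k(t,k^{1/2}x^\perp).
\end{equation*}
The function $b$ is a superposition of plane waves whose wave vectors have length $k$. Hence $(\Delta+k^2)b=0$ in $\R^d$.

On the support of $\widehat g_k$, the function $k(\sqrt{1-|\eta|^2/k}-1)$ and each of its derivatives are $O((1+|\eta|)^2)$ uniformly in $k\ge1$, and they converge to $-|\eta|^2/2$ and its derivatives. Thus, locally uniformly in $t$, the functions $g_k(t,\cdot)$ and $\partial_tg_k(t,\cdot)$ are bounded in $\cS$, and $g_k(t,\cdot)\to e^{it\Delta/2}g$ in $\cS$. In particular, for bounded $t$ and every $N$,
\begin{equation}\label{decay}
 |b(x)|+k^{1/2}\big|k^{-1}\nabla b(x)-i\omega b(x)\big|\le C_Nk^{(d-1)/4}\big(1+k^{1/2}|x^\perp|\big)^{-N}.
\end{equation}

\emph{Step 2.} The open chord lies in $\Omega$ and meets $\Sigma$ transversally at both ends. Hence there is $\delta>0$ such that $y_j+t\omega\notin\overline\Omega$ for $t\in[-2\delta,0)\cup(\ell,\ell+2\delta]$. Choose $\theta\in C_0^\infty(-2\delta,\ell+2\delta)$ with $\theta=1$ on $[-\delta,\ell+\delta]$.

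On the part of $\overline\Omega$ where $t\in\operatorname{supp}\theta'$, the distance $|x^\perp|$ is bounded away from zero. By \eqref{decay}, the function $r=(\Delta+k^2)(\theta(t)b)$ is therefore $O(k^{-\infty})$ in $L^2(\Omega)$. Let $w$ be the convolution of $1_\Omega r$ with the outgoing fundamental solution of $\Delta+k^2$. This convolution maps $L^2(\Omega)$ to $H^2(\Omega)$ with a norm bounded by a power of $k$. Hence $w=O(k^{-\infty})$ in $H^2(\Omega)$, and $B=\theta(t)b-w$ belongs to $\mathcal H_k$.

\emph{Step 3.} By \eqref{decay}, the traces of $B$ and $\nabla B$ are negligible outside fixed neighborhoods of $y_j$ and $y_{j+1}$. Let $\Pi$ be the orthogonal projection onto $\omega^\perp$. For $l=j,j+1$ it maps $T_l$ bijectively onto $\omega^\perp$, with Jacobian $|\omega\cdot\nu(y_l)|=\sin\gamma_l$. In particular, $|x^\perp|\ge c|s|$ at $x=\Psi_l(s)$ for small $s$. Together with \eqref{decay} this gives $k^{-1}\nabla B\sim i\omega B$.

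Put $t_j=0$ and $t_{j+1}=\ell$. At $x=\Psi_l(k^{-1/2}s)$ one has
\begin{align*}
 kt&=kt_l+k^{1/2}\xi_l\cdot s+\tfrac12\big(\omega\cdot\nu(y_l)\big)Q_l(s)+O(k^{-1/2}|s|^3),\\
 k^{1/2}x^\perp&=\Pi s+O(k^{-1/2}|s|^2).
\end{align*}
Dominated convergence, with the majorant provided by \eqref{decay}, yields $B\sim\Phi_j[a]+e^{ik\ell}\Phi_{j+1}[a']$, where
\begin{equation*}
 a(s)=e^{\frac i2(\omega\cdot\nu(y_j))Q_j(s)}g(\Pi s),\qquad
 a'(s)=e^{\frac i2(\omega\cdot\nu(y_{j+1}))Q_{j+1}(s)}\big(e^{i\ell\Delta/2}g\big)(\Pi s).
\end{equation*}
The map $g\mapsto a$ is a linear bijection between the Schwartz spaces, and
\begin{equation*}
 \sin\gamma_j\|a\|^2_{L^2(T_j)}=\|g\|^2_{L^2(\omega^\perp)}=\sin\gamma_{j+1}\|a'\|^2_{L^2(T_{j+1})}.
\end{equation*}
This completes the proof.
\end{proof}

\subsection{Large indices}
On a suitable combination of these beams, $\mathfrak m_k$ reduces to the form $\int(|r'|^2-|r|^2)$ on an interval of length $\sum_j\gamma_j$. This leads to the second main result.

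\begin{theorem}\label{thm_smooth}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with $C^\infty$-boundary. Then the following holds:
\begin{itemize}
\item[(i)] $N_D(k)-N_B(k)\to\infty$ as $k\to\infty$.
\item[(ii)] For every $M\in\N$ there is $n_0$ such that $\lambda_{n+M}\le\Lambda_n$ for all $n\ge n_0$.
\item[(iii)] If $d=2$, then the set of $n$ with $\lambda_{n+1}>\Lambda_n$ is finite and contains only even numbers.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $a_0\in\cS(T_0)$ and put $\mu(a_0)=\sin\gamma_0\|a_0\|^2_{L^2(T_0)}$. Define $a_{j+1}=a_j'$ inductively by Lemma~\ref{lem_beam}, and let
\begin{equation*}
 F_j=e^{ik(\ell_0+\dots+\ell_{j-1})}\Phi_j[a_j],\qquad0\le j\le J.
\end{equation*}
The functions $F_j$ are asymptotically orthogonal, and $\|F_j\|^2_{L^2(\Sigma)}\to\mu(a_0)/\sin\gamma_j$.

After multiplying the beams of Lemma~\ref{lem_beam} by the same phase factors, we obtain $B_j\in\mathcal H_k$, $0\le j<J$, with $B_j\sim F_j+F_{j+1}$ and $k^{-1}\nabla B_j\sim i\omega_jB_j$. The normal component of the last relation reads
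\begin{equation*}
 k^{-1}\partial_\nu B_j\sim-i\sin\gamma_j\,F_j+i\sin\gamma_{j+1}\,F_{j+1}.
\end{equation*}
Its tangential component and \eqref{packet} show that $B_j-F_j-F_{j+1}$ is $o(k)$ in $H^1(\Sigma)$. Since $\mathcal N_0\colon H^1(\Sigma)\to L^2(\Sigma)$ is bounded, \eqref{packet} also gives
\begin{equation*}
 k^{-1}\mathcal N_0B_j\sim\cos\gamma_j\,F_j+\cos\gamma_{j+1}\,F_{j+1}.
\end{equation*}

Consider $u=\sum_{j=0}^{J-1}c_jB_j$ with constants $c_j\in\C$, and put $c_{-1}=c_J=0$. Then
\begin{align*}
 u&\sim\sum_{j=0}^J(c_{j-1}+c_j)F_j,\\
 k^{-1}(\mathcal N_0u-\partial_\nu u)&\sim\sum_{j=0}^J\big(\cos\gamma_j\,(c_{j-1}+c_j)-i\sin\gamma_j\,(c_{j-1}-c_j)\big)F_j .
\end{align*}
As $\mathfrak m_k[u]$ is real, we conclude that $k^{-1}\mathfrak m_k[u]\to I\mu(a_0)$, where
\begin{align*}
 I&=\sum_{j=0}^J\Big(\cot\gamma_j\,|c_{j-1}+c_j|^2+2\operatorname{Im}(c_{j-1}\overline{c_j})\Big)\\
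 &=\sum_{j=0}^J\frac{\cos\gamma_j\,(|c_{j-1}|^2+|c_j|^2)+2\operatorname{Re}(e^{-i\gamma_j}c_{j-1}\overline{c_j})}{\sin\gamma_j}.
\end{align*}

To choose the constants, let $\tau_{-1}=0$, $\tau_j=\gamma_0+\dots+\gamma_j$, and $\Gamma=\tau_J$, so that $\Gamma>\pi$. Put
\begin{equation*}
 r(\tau)=\sin(\pi\tau/\Gamma),\qquad r_j=r(\tau_j),\qquad c_j=(-1)^je^{-i\tau_j}r_j .
\end{equation*}
Then $c_{-1}=c_J=0$ as required, and
\begin{equation*}
 I=\sum_{j=0}^J\frac{\cos\gamma_j\,(r_{j-1}^2+r_j^2)-2r_{j-1}r_j}{\sin\gamma_j}.
\end{equation*}
The $j$-th term is the value of $\int_{\tau_{j-1}}^{\tau_j}(\phi'^2-\phi^2)\,d\tau$ for the solution of $\phi''+\phi=0$ with the boundary values $r_{j-1}$ and $r_j$. Since the interval has length $\gamma_j<\pi$, this solution minimizes the integral among all functions with these boundary values. Therefore
\begin{equation*}
 I\le\int_0^\Gamma(r'^2-r^2)\,d\tau=\frac\Gamma2\Big(\frac{\pi^2}{\Gamma^2}-1\Big)<0 .
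\end{equation*}

Now fix $M\in\N$ and let $a_0$ vary in an $M$-dimensional subspace of $\cS(T_0)$. The function $u$ depends linearly on $a_0$, and the Hermitian forms $a_0\mapsto k^{-1}\mathfrak m_k[u]$ converge to the negative definite form $I\mu$. Hence they are negative definite for all large $k$. For such $k$ the functions $u$ form an $M$-dimensional subspace of $\mathcal H_k$ on which $\mathfrak m_k$ is negative definite. Lemma~\ref{lem_weyl} gives $N_D(k)\ge N_B(k)+M$, which proves (i).

(ii) For $k^2=\Lambda_n$ and large $n$, item~(i) yields $N_D(k)\ge n+M$, that is, $\lambda_{n+M}\le\Lambda_n$.

(iii) This follows from (ii) with $M=1$ and Theorem~\ref{thm_odd}.
\end{proof}

\begin{remark}
For an interval the only trajectory has two reflections, each with $\gamma=\pi/2$, so that $\Gamma=\pi$. This is the equality case of Fenchel's theorem, and Section~\ref{sec_1d} shows that \eqref{payne} then fails at every even index. Hence the assumption $d\ge2$ in Theorem~\ref{thm_smooth} cannot be dropped. Our proof gives no explicit value for $n_0$, and it does not decide whether the finite set in item~(iii) is always empty.
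\end{remark}

\end{document}
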